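# On the Complexity of Computing Uniform Equilibrium in Two-Player Undiscounted Stochastic Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vieille proved in 2000 that every finite two-player general-sum stochastic game has a uniform $\epsilon$-equilibrium, that is, one strategy profile that is an $\epsilon$-equilibrium for all long horizons. The complexity of finding one has remained open. We prove that computing the payoff and the equilibrium play of a uniform $\epsilon$-equilibrium is **PPAD**-complete, with $\epsilon$ given in binary. The play is described by a program of polynomial size, although it may need memory and doubly exponentially small probabilities. We start from the Nash-type function that Deng, Li, Mguni, Wang and Yang used for discounted games, and rebuild it in logarithmic coordinates so that its approximation guarantee does not deteriorate with the horizon. The argument does not assume Vieille's theorem, and so also proves it.

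## 1 Introduction

Stochastic games, introduced by Shapley [21], model agents whose actions determine both their rewards and the state in which they meet next. With discounting, stationary equilibria exist [11]. Without it, good strategies must depend on the history even in the zero-sum Big Match [2]. Mertens and Neyman [16] proved that zero-sum games have a uniform value, and Vieille [26, 27] proved that two-player general-sum games have uniform $\epsilon$-equilibria. A recent account [18] lists existence for more players as unresolved, so two players is the natural setting for a total search problem.

The discounted problem is well understood. Deng et al. [9] showed that computing an approximate Markov perfect equilibrium is **PPAD**-complete, and hardness persists in turn-based games [8, 15]. These results do not reach the undiscounted problem by taking a limit. In Sorin's example [25], the discounted equilibrium payoffs stay bounded away from all uniform equilibrium payoffs.

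Work on undiscounted games has concentrated on the zero-sum case, where nearly optimal strategies can already require doubly exponentially small probabilities [14]. Approximating the value was placed in **TFNP[NP]** [12, 3], and recently in **TFNP** by Asadi and Chatterjee [1].

Less is known for general-sum games. Solan and Vieille [24] give a computable procedure for zero-sum games that extends to several non-zero-sum classes. Bose, Ibsen-Jensen and Totzke [3] find approximate equilibria with respect to bounded-memory strategies in $\mathbf{FNP}^{\mathbf{NP}}$, provided that they exist. There are also bounds for safety objectives [6] and for games that stop almost surely [4]. For the general two-player problem we know of no earlier bound in terms of a complexity class, and of no polynomial bound on the description of equilibrium play.

> **The key question of this paper:** *Is finding an equilibrium of a two-player undiscounted stochastic game harder than finding one of a bimatrix game?*

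We show that it is not: the problem is **PPAD**-complete. In particular, it is not **NP**-hard unless **NP** = **co-NP**. The output consists of the equilibrium payoff and a program that generates the equilibrium play. Deviations are deterred by Mertens–Neyman punishments, which we use but do not output.

### 1.1 Intuitions and a Sketch of the Proof

Hardness comes from bimatrix games. Membership has three steps.

**i)** As in [9], we define a Lipschitz function on stationary strategies that imitates Nash's map [17] state by state, and pass from local to global optimality. In [9] this passage loses a factor equal to the horizon, which here is doubly exponential. We encode probabilities and *differences* of values logarithmically, and divide the gain of an action by the expected movement of the value. The loss then becomes polynomial (Lemma 3 and Theorem 2).

**ii)** With polynomially many such fixed points, we remove all sets in which player 1 can confine player 2. Each set receives a way to stay forever, or a way to leave, that is acceptable to both players (Lemmas 7 and 8).

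**iii)** We compute one more fixed point in the reduced game, with player 2 trembling less on costlier actions. It need not be an equilibrium. We reschedule its rare events using deadlines, and the result is one (Lemmas 9–11).

Steps ii) and iii) follow the architecture of Vieille's proof. Blocking, solvable and controlled sets come from [26]. The fixed point in which one player best-replies while the other's actions are graded by cost, and the analysis of its exits, come from [27]. Simon [22] gave another proof of that part, and showed that small one-stage gains can be policed by statistical tests when there are finitely many states. These proofs use exact values and limits. Our contribution is a version in which every object has polynomial size and exponential precision suffices.

## 2 Stochastic Games

**Definition 1 (Stochastic game).** A two-player stochastic game has a set $S$ of $n$ states and action sets $A,B$ of size at most $m$. Its transition probabilities $p(t|s,a,b)$ and rewards $r_1(s,a,b),r_2(s,a,b)\in[0,1]$ are rational. Both players observe all past states and actions.

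**Definition 2 (Uniform $\epsilon$-equilibrium).** A strategy profile is a uniform $\epsilon$-equilibrium from $s_0$, with payoff $w\in\mathbb R^2$, if the following holds for all sufficiently large $T$. The expected average reward over $T$ stages is within $\epsilon$ of $w$, and no unilateral deviation raises the deviator's expected average by more than $\epsilon$.

Let $v_{i,\lambda}$ be the normalized value, at discount rate $\lambda$, of the zero-sum game in which player $i$ maximizes $r_i$. Let $v_i=\lim_{\lambda\to0}v_{i,\lambda}$.

**Fact 1 [16].** For every $\theta>0$ and every initial state $s$, the opponent of $i$ has a strategy that holds the expected average reward of $i$ to $v_i(s)+\theta$ in all sufficiently long horizons.

**Fact 2 [19].** There is an explicit $K_1=2^{\mathrm{poly}(n,m)}$ with the following property. Take a zero-sum game with at most $2n$ states, at most $m+1$ actions, rewards in $[-1,2]$, and data with a common denominator $N\le2^l$, where $l\ge1$. Then:

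- (a) $\|v_\lambda-v\|_\infty\le2^{-k}$ whenever $\lambda\le2^{-K_1(l+k)}$;
- (b) the distance from $v(s)$ to a multiple of $1/N$ is either zero or at least $2^{-K_1l}$.

Part (a) is Theorem 3 of [19]. Part (b) follows from the degree and height bounds proved there, by Liouville's inequality.

A *float* is a number $q2^e$, with the rational $q$ and the integer $e$ written in binary. A *sparse number* is a sum of floats. Sums, products and signs of sparse numbers can be computed exactly in polynomial time [1], and so can approximations by floats with relative error $2^{-k}$. Distributions are stored as vectors of sparse weights.

**Fact 3 [13, 23, 12].** Suppose that each transition probability of an absorbing Markov chain with at most $n$ states changes by a factor $1\pm\zeta$. Then its absorption probabilities change by a factor $(1\pm\zeta)^{O(n)}$. Absorption probabilities, expected numbers of visits, and stationary distributions of irreducible chains can be computed with relative error $2^{-k}$ in polynomial time, by subtraction-free state elimination on floats.

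Throughout, $O(\cdot)$ hides factors polynomial in $n$ and $m$. The tolerance $\theta$ is a power of two below the inverse of a sufficiently large such polynomial. In a one-stage expectation, $t$ denotes the next state.

## 3 The Class PPAD and the Uniform Equilibrium Problem

**PPAD** [20] consists of the search problems reducible to End of the Line: given a succinct directed graph with in-degrees and out-degrees at most one, and a source, find another source or a sink.

We use two standard properties. First, let a self-map of a box have a Lipschitz constant of polynomial bit length, and suppose it can be evaluated within $2^{-k}$ in polynomial time. Then finding a point that it moves by at most $2^{-k}$ is in **PPAD** [20, 10]. Second, **PPAD** is closed under polynomial-time Turing reductions [5]. Accordingly, "compute" below means "compute in polynomial time with a **PPAD** oracle".

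A *plan* is a program that maps a history to a pair of mixed actions, in time polynomial in the input size and the length of the history.

**Definition 3 (Uniform Equilibrium).** The input is a stochastic game, a state $s_0$, and a rational $\epsilon>0$ in binary. The output is a vector $w$ and a plan. There must be a uniform $\epsilon$-equilibrium with payoff $w$ whose distribution on infinite plays is within total variation distance $\epsilon$ of that of the plan.

**Theorem 1 (Main Theorem).** Uniform Equilibrium is **PPAD**-complete.

**Lemma 1.** Uniform Equilibrium is **PPAD**-hard.

*Proof.* Given a bimatrix game, let the first pair of actions lead to an absorbing state with the corresponding payoffs. The first-stage actions of a uniform $\epsilon$-equilibrium form an $\epsilon$-Nash equilibrium, so those of the plan form a $5\epsilon$-Nash equilibrium. Finding one is **PPAD**-hard [7]. ∎

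The rest of the paper proves the other direction.

**Lemma 2.** Uniform Equilibrium is in **PPAD**.

## 4 On Fixed Points in Logarithmic Coordinates

In a *stopping game*, a stage may end the play with terminal payoffs $f_1,f_2\in[-2,2]$, and there are no other rewards. Action sets may depend on the state. Given a potential $W:S\to\mathbb R$ and a payoff $f$, a stage played at $s$ has a *drift* $d$ and a *spread* $e$:

- if the next state is $t$, then $d=W(t)-W(s)$ and $e=|d|$;
- if the play ends, then $d=f-W(s)$ and $e=|f|+|W(s)|$.

We write $d_i(s,x,y)$ and $e_i(s,x,y)$ for their expectations under mixed actions $x,y$, with potential $W_i$ and payoff $f_i$.

**Lemma 3.** Let $\gamma\le1/(8n)$ and $D=\|W\|_\infty$. Consider any strategy pair with expected duration at most $T$.

(a) If the conditional expectations satisfy $d\ge-\gamma e-\eta$ at every stage, then
$$\mathbb Ef\ge W(s_0)-O(\gamma)(D+\mathbb E|f|)-2\eta T.$$
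The same holds with signs reversed. It also holds if play may be interrupted, with the current value of $W$ as payoff.

(b) If they satisfy $|d|\le\gamma e+\eta$ at every stage, then $\mathbb E\sum e=O(1+D+\eta T)$.

*Proof.* Let $\psi(z)=\sum_t|z-W(t)|$ and $\Psi(z)=z+2\gamma\psi(z)$. Put $\sigma_s=1+2\gamma\sum_t\operatorname{sgn}(W(s)-W(t))\in[\frac12,\frac32]$. The term $t=s$ of $\psi$ has a kink at $W(s)$ and the other terms are convex. Hence, for all $z$,
$$\Psi(z)-\Psi(W(s))\ge\sigma_s\big(z-W(s)+\gamma|z-W(s)|\big).\tag{1}$$
Sum (1) over the stages, with $z=f$ in the last one. In that stage $e$ exceeds $|d|$ by at most $|f|+D$. Since $|\Psi(z)-z|\le2n\gamma(|z|+D)$, part (a) follows.

Likewise, $\psi$ increases in expectation by at least $\mathbb E|d|-n|\mathbb Ed|$ in each stage. Summing, and using $n\gamma\le1/8$, gives (b). ∎

We now define the function. Its parameters are $\gamma\le\theta$, a float $T\ge1$, and a float $\eta\le\gamma/T$. Optionally there are *tremble* parameters $M,\kappa$, with $\kappa\le\theta$ and $2^{-M\kappa}\le\gamma\le\theta\kappa$. We assume that $T$ bounds the expected duration under all strategy pairs. With trembles, we assume this only when player 2 always gives each action probability at least $2^{-8M}$.

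Choose an integer $\Lambda=O(\log(1/\eta))$ with $2^{-\Lambda}\le\eta^2$ and $\eta(2^{(\Lambda-1)/(2n)}-1)>3$. The coordinates are $z_i(s)\in[-\Lambda,\Lambda]$ and $\ell_1(s,a),\ell_2(s,b)\in[-\Lambda,0]$. With $\mathcal Z_i=\{0\}\cup\{z_i(s):s\in S\}$, they encode
$$W_i(s)=\int_0^{z_i(s)}\eta\,2^{\operatorname{dist}(u,\mathcal Z_i)}\,du,\qquad x_s(a)\propto2^{\ell_1(s,a)}.$$

The *cost* of action $b$ is $\chi(s,b)=\max(0,-d_2(s,x,b))$, evaluated with $W_2$ clipped to $[-3,3]$. The mixed action $\hat b$ plays each $b'$ with probability $2^{-M(\kappa+\chi(s,b'))}$, and $b$ with the remaining probability. Without trembles, $\hat b=b$. Let $y_s$ mix the $\hat b$ with weights proportional to $2^{\ell_2(s,b)}$. The relative gains are
$$\rho_1(s,a)=\frac{d_1(s,a,y)}{e_1(s,a,y)+\eta},\qquad\rho_2(s,b)=\frac{d_2(s,x,\hat b)}{e_2(s,x,\hat b)+\eta},\qquad\bar\rho_i(s)=\max\rho_i(s,\cdot).$$
With $\gamma'=\gamma/100$, the function $\mathcal F$ makes the following updates and clips the result to the box:
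$$z_i(s)\mapsto z_i(s)+\bar\rho_i(s),\qquad\ell_i(s,\cdot)\mapsto\ell_i(s,\cdot)+\rho_i(s,\cdot)-\bar\rho_i(s)+\gamma'.$$

**Lemma 4.** $\mathcal F$ is $O(1+M)$-Lipschitz, where $M=0$ without trembles. It can be evaluated within $2^{-k}$ in polynomial time.

The proof is in Appendix A.

**Theorem 2.** One can compute stationary strategies $x,y$ and potentials with $\|W_i\|_\infty\le3$ such that the following hold at every state.

- **(F1)** $d_1(s,a,y)\le\gamma e_1(s,a,y)+\eta$ for all $a$. If $x_s(a)>0$, the same bound holds for $|d_1(s,a,y)|$.
- **(F2)** $|d_2(s,x,y)|\le\gamma e_2(s,x,y)+\eta$, and $d_2(s,x,b)\le\gamma e_2(s,x,b)+\eta+\phi$ for all $b$. Here $\phi=O(2^{-M\kappa})$ with trembles and $\phi=0$ without.
- **(F3)** With trembles, $y_s(b)\ge2^{-M(\chi(s,b)+2\kappa)}$. If $\chi(s,b)\ge2\kappa$, then also $y_s(b)\le2^{-M\chi(s,b)}$.

The weights of $x,y$, and the gaps between consecutive elements of $\{0\}\cup W_i(S)$, are dyadic floats with $O(\log(1/\gamma))$ significant bits.

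*Proof.* By Lemma 4 we can compute a point that $\mathcal F$ moves by at most $\gamma'/2$. At this point $\bar\rho_i(s)\ge-\gamma'/2$ unless $z_i(s)<1-\Lambda$, and $\bar\rho_i(s)\le\gamma'/2$ unless $z_i(s)>\Lambda-1$.

Let player $i$ use maximizers of $\rho_i$ against the other's stationary strategy. Interrupt play when $z_i<1-\Lambda$, where $W_i\le0$. Lemma 3(a) gives $W_i\le2+O(\gamma)(1+\|W_i\|_\infty)$. The lower bound is symmetric, so $\|W_i\|_\infty\le5/2$.

If $|z_i(s)|\ge\Lambda-1$, then two consecutive points of $\mathcal Z_i$ between $0$ and $z_i(s)$ are at least $(\Lambda-1)/n$ apart. This forces $|W_i(s)|>3$, which is impossible. Hence $|\bar\rho_i(s)|\le\gamma'/2$ everywhere.

A maximizer of $\rho_i(s,\cdot)$ has $\ell_i\ge-1$. An action with $\rho_i\le\bar\rho_i-2\gamma'$ has $\ell_i\le1-\Lambda$. Set the weights of the latter actions to zero, keeping the trembles. This changes drifts and spreads by $O(\eta^2)$. The remaining actions have $|\rho_i|\le3\gamma'$, and $\hat b$ differs from $b$ by $O(2^{-M\kappa})$. This gives (F1) and (F2).

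An action of cost at least $\kappa$ has $\rho_2\le-\kappa/10$, so it survives only as a tremble. This gives (F3).

Finally, round the weights and gaps with relative error $\gamma'$. Drifts change by at most $10\gamma'$ times the spreads, and costs change by $O(\gamma)$. The stated bounds absorb both errors. ∎

## 5 PPAD Membership of Uniform Equilibrium

We absorb relative errors by *tilting*. Let $\langle z\rangle_j=(1+\theta)^jz$ for $z\ge0$, and $\langle z\rangle_j=(1+\theta)^{-j}z$ for $z<0$. Tilts are increasing in $z$ and compose by adding indices. They satisfy $\langle-z\rangle_j=-\langle z\rangle_{-j}$. For the bounded indices that we use,
$$\langle z\rangle_{j+1}\ge\langle z\rangle_j+\theta|z|/2,\qquad\langle z\rangle_j=z\pm O(\theta)|z|.$$

### 5.1 Computing the Threat Levels

The next two lemmas hold with the players' roles exchanged as well. Their proofs are in Appendices B.1 and B.2.

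**Lemma 5.** Let $|f|\le3/2$.

(a) Consider a zero-sum stopping game with payoff $f$ and a given bound $T$ on its expected duration. Suppose player 2 can end the play with payoff $0$ at any state. Given a float $\xi\in(0,1)$, one can compute a stationary $x$ with this property: if the value is at least $-\xi$ everywhere, then $x$ guarantees $\mathbb E\langle f\rangle_3\ge-2\xi$ from every state.

(b) Let $f$ be a function of the next state, and fix $s$. One can compute $\xi\in(0,\theta]$ and one of the following: a mixed action $x$ with $\mathbb E[\langle f\rangle_4|s,x,b]\ge0$ for all $b$, or a correct report that the matrix game $\mathbb E[f|s,a,b]$ has value below $-\xi$.

Let $V_i$ be a function on states that equals $c$ on a set $L$. The stopping game $\Gamma_i(L,\lambda)$ is played on $L$ as follows.

- With probability $\lambda$, a stage ends the play and pays $r_i-c$.
- Otherwise the state moves according to $p$. Moving to $t\notin L$ ends the play and pays $V_i(t)-c$.
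- The opponent of $i$ has an extra action that ends the play and pays $0$.

**Lemma 6.** One can compute sparse vectors $V_i$ with $v_i-O(\theta)\le V_i\le v_i$ such that:

- **(V1)** At each $s$, player $i$ has a mixed action that ensures $\mathbb EV_i(t)\ge V_i(s)$.
- **(V2)** Given a float $\xi>0$, one can compute $\lambda_0>0$ such that every $\Gamma_i(L,\lambda)$ with $\lambda\le\lambda_0$ has value at least $-\xi$.

We cannot decide which states have equal values under $v_i$. The level sets of $V_i$, however, are known exactly, and (V2) lets us use them in place of those of $v_i$.

### 5.2 Reducing the Game

A mixed action of player $i$ is *safe* at $s$ if it ensures $\mathbb E\langle V_i(t)-V_i(s)\rangle_4\ge0$ against every action of the opponent. Using (V1) and Lemma 5(b), we compute a safe action $y^\circ_s$ of player 2 at every state.

A *move* is a triple $(s,x,y)$. Its *threat* is $\max_a\mathbb E[V_1(t)|s,a,y]$ for player 1, and $\max_b\mathbb E[V_2(t)|s,x,b]$ for player 2.

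**Definition 4 (Cell).** Let $C$ be a set on which $V_2$ equals a constant $c_2$. Put $c_1=\max_CV_1$ and $H=\max_{s\in C,a}\mathbb E[V_1(t)|s,a,y_s^\circ]$. We call $C$ a *cell with slack $\varrho$* if it comes with the following data.

- **(C1)** At each $s\in C$ there is a mixed action $\bar x_s$ such that every $b$ either keeps the play in $C$ against $\bar x_s$, or has $\mathbb E[\langle V_2(t)-c_2\rangle_4|s,\bar x_s,b]<0$.
- **(C2)** There is a family of moves, called *links*, that stay in $C$ and connect it strongly. Their threats are at most $\max(c_1,H)+\varrho$ for player 1 and $c_2+\varrho$ for player 2.

To *go to* a state of a cell, the players repeatedly use a link that can bring them closer to it. An *exit routine* has one or two moves, called *trials*. The players go to the state of each trial in turn and play the trial, cyclically, until the state leaves $C$.

**Lemma 7.** For every cell one can compute one of the following.

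(a) An exit routine that leaves $C$ almost surely. Its exit state has a law $Q$ that does not depend on the initial state, and:

- **(R1)** $\mathbb E_Q\langle V_i(t)-c_i\rangle_5\ge0$ for $i=1,2$;
- **(R2)** all links and trials have threats at most $\mathbb E_QV_i+\varrho+O(\theta)$;
- **(R3)** given any history of the routine, and also given one player's current action, the law of the exit state is within $O(\theta)$ of $Q$ in total variation.

(b) A *stay routine*, which is a plan that never leaves $C$, together with $g\in[0,1]^2$ satisfying $g_i\ge c_i-O(\theta)$. Its average reward converges almost surely to a limit within $O(\theta)$ of $g$. Its threats are at most $c_i+\varrho$.

The proof is in Appendix B.3.

Disjoint cells with routines define a *reduced game*. The states of a cell with a stay routine are *terminal*, with payoff $g$. The states of a cell with an exit routine are *chance states*: each player has a single action, and the next state has law $Q$. All other states are *free* and remain unchanged.

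**Lemma 8.** One can compute a reduced game whose cells have slack $O(\theta)$, a vector $U$ with $\|U-V_2\|_\infty\le\theta$, and a float $\zeta>0$, with the following property. At every non-terminal state $s$, player 2 has a mixed action $y_s^*$ such that
$$\mathbb E[\langle U(t)-U(s)\rangle_8\,|\,s,a,y_s^*]\ge\zeta\quad\text{for all }a.\tag{2}$$

*Proof.* Start with no cells and proceed in rounds. At the start of a round, set $U=V_2+\theta$ on terminal states and $U=V_2$ elsewhere. Call the non-terminal states *active*. Repeatedly test active states $s$ as follows.

- At a chance state, test whether $\mathbb E_Q\langle U(t)-V_2(s)\rangle_8>0$. If so, let $\xi\le\theta$ be a positive float below this number.
- At a free state, apply Lemma 5(b) to $f=-\langle U(t)-V_2(s)\rangle_8$. The test succeeds if the value is reported to be below $-\xi$. Otherwise we obtain $\bar x_s$ with $\mathbb E[\langle U(t)-V_2(s)\rangle_4|s,\bar x_s,b]\le0$ for all $b$.

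After a successful test, deactivate $s$ and raise $U(s)$ by $\xi/4$. Then (2) holds at $s$ with margin $\xi/2$, and later increases of $U$ preserve it. If all states are deactivated, we are done.

Otherwise a complete pass has no successful test. Let $D$ be the set of active states with the largest value $c_2$ of $V_2$.

Suppose that $b$ can leave $D$ against $\bar x_s$ at a free $s\in D$. Either it can reach an inactive state, where $U>V_2$, or all its successors have $V_2\le c_2$ and one has $V_2<c_2$. In both cases $\mathbb E\langle V_2(t)-c_2\rangle_4<0$. In particular, the safe action $y_s^\circ$ uses only actions that stay in $D$.

At a chance state of $D$, (R1) and the failed test imply that $Q$ is supported in $D$. Indeed, an inactive successor or a change of $V_2$ would make the tested expectation positive. All states of a cell undergo the same test, so $D$ is a union of free states and cells.

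Form a graph on these free states and cells. A free state points to its successors under $\bar x_s$ and the actions that stay in $D$. A cell points to the support of its $Q$. Let $C$ be the union of the vertices in a bottom strongly connected component.

Then $C$ is a cell. Property (C1) was just shown at free states, and is inherited inside old cells. The links are the old links and trials, together with one move at each free state. In that move, player 1 plays $\bar x_s$ and player 2 plays $y_s^\circ$, mixed with weight $\theta$ with the uniform distribution on the actions that stay in $D$. Since each old $Q$ is supported in $C$, (R2) gives (C2), with the slack increased additively by $O(\theta)$.

Replace the old cells inside $C$ by $C$, and apply Lemma 7. The set $C$ contains a free state or at least two old cells, because an exit routine leaves its own cell. So twice the number of free states plus the number of cells decreases, and there are at most $2n+1$ rounds. ∎

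### 5.3 The Approximation Guarantee

View the reduced game as a stopping game, and let $p_0$ be a positive float below all its positive transition probabilities. Set
$$n_0=(1+n+2nm)^2,\qquad\kappa=\theta\,12^{-n_0-1},\qquad\gamma=\theta^2\kappa.$$
Choose an integer $M$ with $2^{-M\kappa}\le\gamma\zeta p_0$. By (2), against every $a$ some $b$ increases $U$ with positive probability. So $T=n(p_02^{-8M})^{-n}$ is a valid bound on the duration.

Apply Theorem 2 with these trembles and $\eta=\gamma/T$, obtaining $x,y,W_1,W_2$. Put $W_i=g_i$ on terminal states.

**Levels.** Let $N(s)$ be the expected number of stages at $s$ under $(x,y)$, summed over all non-terminal initial states. Let $N(s,a)=N(s)x_s(a)$. For each positive $N(\cdot)$, compute an approximation $\nu(\cdot)$ of $M^{-1}\log_2N(\cdot)$ with error at most $1/M$.

Consider the numbers $0$, $\nu(s)$, $\nu(s,a)$ and $\chi(s,b)$. By the pigeonhole principle, there is $\delta=\theta\,12^{-j}$ with $0\le j\le n_0$ such that any two of them differ by at most $\delta$ or by at least $12\delta$. They therefore fall into groups. The *level* of a number is the least member of its group. A level is *positive* if it lies above the group of $0$.

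An action $b$ is *costly* at $s$ if $\chi(s,b)$ has positive level, and *cheap* otherwise. Let $\tilde y$ be $y$ conditioned on cheap actions.

**Cores.** For a positive level $u$, let $x_s^u$ be $x_s$ conditioned on the actions with $\nu(s,a)\ge u$. The *edges of level $u$* are the possible transitions under $(x^u,\tilde y)$ from states with $\nu(s)\ge u$. A *core of level $u$* is a strongly connected component of the resulting graph on these states. The cores of the lowest positive level $u_0$ are called *regions*.

**Items.** A region $R$ has two kinds of *items*. Each item has a mass and a random outcome, which is a state.

- A *departure* is a pair $(s,a)$ with $s\in R$, $x_s(a)>0$ and $\nu(s,a)<u_0$. Its mass is $N(s,a)$, and its outcome has law $p(\cdot|s,a,\tilde y)$.
- A *call* belongs to a core $F\subseteq R$ of some level $u$. It consists of the *events* $(s,b)$ with $s\in F$ for which both $\nu(s)$ and $\chi(s,b)$ have level $u$. An event has mass $N(s)y_s(b)$ and outcome $p(\cdot|s,x^u,b)$. The call selects an event in proportion to mass. We keep only calls of total mass at least $\theta$.

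Write $W_i(R)$ for the value of $W_i$ at a fixed state of $R$. The following lemma is proved in Appendix B.4.

**Lemma 9.**

(a) $W_i\ge V_i-O(\theta)$. At a free state $s$, the threats of $(s,x_s,y_s)$ are at most $W_i(s)+O(\theta)$.

(b) No edge of level $u$ leaves a core of level $u$. On each region, $W_i$ is constant up to $O(\theta)$. Also $\tilde y_s$ and $x_s^u$ are within $O(\theta)$ of $y_s$ and $x_s$.

(c) The outcome of each item of $R$ has $\mathbb EW_1=W_1(R)\pm O(\theta)$. The outcome of each event of a call of level $u$ has $\mathbb EW_2=W_2(R)-u\pm O(\theta)$.

(d) Let a call have core $F$ and level $u$. For $s\in F$, we have $V_2(s)\le W_2(R)-u+O(\theta)$. If $s$ is free, the same bound holds for player 2's threat in $(s,x_s,y_s)$.

(e) Consider a chain that follows $(x,\tilde y)$ outside regions, and from each region jumps to the outcome of a random item. Suppose that items, and events within calls, are selected in proportion to mass up to factors $1\pm O(\theta)$. Then the chain terminates almost surely, and its expected payoff is $W_i\pm O(\theta)$ from every state.

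### 5.4 Constructing the Plan

At chance states the plan runs the exit routine to completion, and at terminal states it runs the stay routine. At free states outside regions it plays $(x,\tilde y)$. On reaching a region $R$, it starts a *visit* that realizes one item. The outcome of that item is then treated as a new initial state.

A call is *full* if its core is all of $R$. There is at most one full call. Order the other items by increasing $\mathbb EW_2$, and put the full call last. Let $\pi_j$ be the mass of item $j$ divided by the total mass of items $j,j+1,\dots$.

Within a core of level $u$, the players go to a state by playing $(x^u,\tilde y)$ until they reach it. A *try* of $(s,a)$ at rate $\beta$ goes to $s$ and plays $((1-\beta)x_s^u+\beta a,\tilde y_s)$. It *succeeds* if $a$ is played. The visit processes the items in order.

- **Departure $(s,a)$.** Make up to $k_j$ tries in $R$, with total success probability $\pi_j$. A success ends the visit. After $k_j$ failures, pass to the next item.
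- **Call with core $F$ of level $u$.** Go to $F$. Choose a pair $(s,a)$ that gives an edge of level $u_0$ from $F$ to $R\setminus F$. By Lemma 9(b), $a$ is outside the support of $x_s^u$. Make up to $k_j$ tries in $F$, with total *failure* probability $\pi_j$. After a success, pass to the next item. After $k_j$ failures, *enforce* the call.
- **Last item.** A departure is tried at rate $\theta$ until it succeeds. A call is enforced on reaching $F$.

To enforce a call, cycle through its events $(s,b)$. For each, go to $s$ within $F$ and play $(x_s^u,(1-\beta)\tilde y_s+\beta b)$, where $\beta$ is $\theta$ times the event's share of the call's mass. The visit ends when a costly action is played.

To obtain a total failure probability $q$, use $k=\lceil\theta^{-1}\ln(1/q)\rceil$ tries at rate $1-q^{1/k}\le\theta$. Polynomially many bits make both $q$ and $1-q$ accurate to a factor $1\pm\theta$. Thus the plan realizes a chain as in Lemma 9(e).

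Let $Z_i$ be the conditional expectation, given the history, of the payoff $g_i$ of the stay routine eventually reached. It is a martingale with initial value $W_i(s_0)\pm O(\theta)$. The *advantage* $\mathrm{adv}_i$ of a stage is the expected change of $Z_i$, given the history and the action of player $i$.

**Lemma 10.** Along the plan:

- **(P1)** the threat of the current move for player $i$ is at most $Z_i+O(\theta)$;
- **(P2)** $|\mathrm{adv}_i|=O(\theta)$ at every stage, and $\mathbb E\sum\mathrm{adv}_i^2=O(\theta)$.

The proof is in Appendix B.5.

**Lemma 11.** There is a uniform $O(\theta^{1/3})$-equilibrium with payoff $W(s_0)$ whose play is within $O(\theta^{1/3})$ of the plan in total variation.

*Proof.* The players follow the plan until an *alarm*. Afterwards each uses the strategy of Fact 1 against the other, so the deviator need not be identified. The alarm sounds in four cases.

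1. An action outside the prescribed support is played.
2. A player's accumulated advantage exceeds $\theta^{1/3}$.
3. Stage $T_1$ is reached before a stay routine starts.
4. After stage $T_2\ge T_1$, the average reward so far of a player $i$ exceeds $g_i+O(\theta)$. The threshold is set at least $\theta$ above the almost sure limit in Lemma 7(b).

Advantages are martingale differences. By (P2) and Kolmogorov's inequality, case 2 has probability $O(\theta^{1/3})$ under the plan. Cases 3 and 4 have probability at most $\theta$ for large $T_1,T_2$. This proves the claims about the play and the payoff.

Fix a large horizon and a deviation by player $i$, which we may assume to be pure. Stop when the alarm has sounded, when a stay routine has started, or when $i$ is about to leave the support. This happens by stage $T_1$. Until then, $Z_i$ minus the accumulated advantage is a martingale under the deviation. By case 2 and (P2), the expectation of $Z_i$ at the stopping time is at most $W_i(s_0)+O(\theta^{1/3})$.

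It remains to bound the deviator's conditional payoff by $Z_i+O(\theta)$. By (V1), $V_i(s)$ is at most the threat of any move at $s$. By (P1) and $v_i\le V_i+O(\theta)$, the punishment therefore holds the deviator to $Z_i+O(\theta)$. This is so whether it starts now or after an action outside the support.

In a stay routine we have $Z_i=g_i$. The same bound then applies to any later punishment, and case 4 bounds the average reward before it. The first $T_2$ stages, and the time the punishment needs to take effect, are negligible in long horizons. ∎

**The choice of $\theta$ (proof of Lemma 2).** Take $\theta=\epsilon^3/\mathrm{poly}(n,m)$, rounded down to a power of two. By Lemma 11, the plan and a rational approximation of $W(s_0)$ form a valid output.

The algorithm makes polynomially many calls to Theorem 2. The number of significant bits returned by a call depends only on $\gamma$, so it does not grow from call to call. Each exponent is at most $2^{\mathrm{poly}}$ times the earlier exponents, for a fixed polynomial. Its bit length therefore grows only additively. All sparse numbers are expressions of bounded degree in these floats and the input. So the algorithm runs in polynomial time with a **PPAD** oracle, and Lemma 2 follows from [5]. ∎

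## 6 Conclusion

Equilibrium payoffs and equilibrium play in two-player undiscounted stochastic games are exactly as hard to compute as Nash equilibria of bimatrix games. The main tool is a Nash-type function whose errors are relative to the movement of the potential, so that they do not accumulate over long horizons. Our argument uses two players in an essential way: one best-replies while the other is made to leave, and both can punish at once. We have not addressed subgame perfection, or the complexity of executing the Mertens–Neyman punishments.

## Appendix A. Detailed Proofs from Section 4

**Proof of Lemma 4.** Move every coordinate by at most a sufficiently small $\zeta$. The integrand defining $W_i$ changes by a factor $1\pm O(\zeta)$. The endpoints move by at most $\zeta$, within intervals where the integrand is at most $2\eta$. So each quantity $X$ of the form $W_i(s)$ or $W_i(t)-W_i(s)$ changes by $O(\zeta)(|X|+\eta)$.

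The clipped potential, and hence each cost, changes by $O(\zeta)$. Every probability in $x$, $y$ and $\hat b$ therefore changes by a factor $1\pm O((1+M)\zeta)$. It follows that $d_i$ and $e_i$ change by $O((1+M)\zeta)(e_i+\eta)$. Since $|d_i|\le e_i$, the relative gains change by $O((1+M)\zeta)$. Maxima and clipping preserve this bound.

For evaluation, sort $\mathcal Z_i$. Consecutive points at distance $l$ give a gap $2\eta(2^{l/2}-1)/\ln2$ in $W_i$, and every difference of potentials is a signed sum of gaps with a common sign. Floating-point arithmetic thus gives each term of $d_i$ and $e_i$ with small relative error, treating $f_i$ and $W_i(s)$ as separate terms. This gives $\rho_i$ with small additive error. ∎

## Appendix B. Detailed Proofs from Section 5

### B.1 Proof of Lemma 5

**(a)** Apply Theorem 2 without trembles, with $f_1=\langle f\rangle_1$, $f_2=-\langle f\rangle_2$, $\gamma=\theta^2$ and $\eta=\gamma\xi/T$. Let $D=\max_i\|W_i\|_\infty$, and write $o$ for quantities of size $O(\gamma)(D+\xi)$. In Lemma 3(a), one tilt absorbs the term $O(\gamma)\mathbb E|f|$. We obtain three bounds.

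- Against $y$, every strategy has $\mathbb Ef\le W_1+o$. So $W_1\ge-\xi-o$.
- Under $(x,y)$, we have $W_1+W_2\le o$, because $f_1+f_2\le-\theta|f|/2$.
- Applying (F2) to the stopping action gives $W_2\ge-2\eta$.

Together these give $D\le\xi+o$, so $o=O(\gamma)\xi$. By (F2) and Lemma 3(a), $x$ guarantees $\mathbb E\langle f\rangle_3\ge-W_2-o\ge-2\xi$.

**Truncation.** Let $K=3n+6$. Given a float $\tau_0\le\theta$, put $\tau_{j+1}=\tau_j^K$ and $\xi=\tau_{2nm+2}$. For any $2nm$ probabilities, there is $\tau=\tau_j$ with $j\le2nm$ such that none of them lies in $(\tau^K,\tau)$. The *truncation* $x^0$ of a mixed action $x$ deletes the entries that are at most $\tau^K$ and renormalizes.

Suppose that each product $p(t|s,a,b)|f(t)|$ is zero or at least $\tau_0$. Then
$$\mathbb E[\langle f\rangle_3|s,x,b]\ge-O(\xi)\quad\Longrightarrow\quad\mathbb E[\langle f\rangle_4|s,x^0,b]\ge0.\tag{3}$$
Indeed, truncation changes the expectation by $O(\tau^K)$. Under $(x^0,b)$, either $f$ vanishes or $\mathbb E|f|\ge\tau^2$. In the latter case the extra tilt adds at least $\tau^3/2$.

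**(b)** Choose $\tau_0$ as required for (3). Apply (a) to the one-stage game with a stopping action added, truncate the result, and test the desired inequalities exactly. By (3), the test passes if the value is at least $-\xi$. ∎

### B.2 Proof of Lemma 6

We treat player 1 and drop the index. Given a vector $V$, the *capped game* gives player 2 an extra action at each $s$, which fixes the reward at $V(s)$ from that stage on. Its discounted values are at most $V$. We compute $V\ge v-O(\theta)$ for which the capped game has limit value exactly $V$.

Let $l_0$ be a polynomial bound on the bit lengths of the input, of $\theta$, and of the mantissas in Theorem 2 for $\gamma=\theta$. Put $l_{j+1}=K_2l_j$, where $K_2=2^{\mathrm{poly}(n,m)}$ is sufficiently large compared with $K_1$. Let $\lambda=2^{-l_{n+2}}$.

Apply Theorem 2, with $\gamma=\theta$ and $\eta=\theta\lambda$, to the game that ends with probability $\lambda$ in each stage and then pays $(r,-r)$. Put $u=-W_2$. Lemma 3(a) gives $W_1\ge v_\lambda-O(\theta)$ and $W_1+W_2\le O(\theta)$. Hence $u\ge v-O(\theta)$ by Fact 2(a).

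By (F2), for all $s,b$,
$$(1-\lambda)\,\mathbb E\big[u(t)-u(s)+\theta|u(t)-u(s)|\big]\ge-\lambda\big(r(s,x,b)-u(s)\big)-5\theta\lambda.$$
Let $\Psi$ be as in (1), for the potential $u$. For a suitable multiple $c_0=O(\theta)$ of $\theta$, the vector $X=\Psi(u)-c_0$ then satisfies
$$\lambda r(s,x,b)+(1-\lambda)\mathbb E[X(t)|s,x,b]\ge X(s)\quad\text{for all }s,b.\tag{4}$$

The set $\{0\}\cup u(S)$ has at most $n$ gaps. So for some $j\le n$, no gap lies in $[2^{-l_{j+1}},2^{-l_j})$. Replace the gaps below this interval by zero, obtaining $u^\circ$. Define $V$ from $u^\circ$ by the same formula that defines $X$ from $u$. Then $\|V-X\|_\infty\le\xi$ for some $\xi=O(2^{-l_{j+1}})$ with $\xi\ge2^{-l_{j+1}}$. Moreover, the capped game has a common denominator of $O(l_j)$ bits.

By (4) and $X-\xi\le V$, the strategy $x$ guarantees $X-\xi\ge V-2\xi$ in the $\lambda$-discounted capped game. By Fact 2(a), the limit value of that game lies between $V-3\xi$ and $V$. By Fact 2(b), it equals $V$. Since player 2 may ignore the extra action, $V\le v$.

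For (V1), take a limit point of optimal stationary strategies of the discounted capped games as the rate tends to zero.

For (V2), Fact 2(a) gives $\lambda_0$ such that, for every rate at most $\lambda_0$, the capped value $X'$ satisfies $V-\xi\le X'\le V$. An optimal stationary strategy makes $X'-c$ a submartingale in $\Gamma(L,\lambda)$, because the payoffs for leaving $L$ and for stopping are at least $X'-c$. So it guarantees $-\xi$. ∎

### B.3 Proof of Lemma 7

Let $L=\{s\in C:V_1(s)=c_1\}$ and $\Delta_i^j=\langle V_i(t)-c_i\rangle_j$. On $C$ we have $\Delta_2^j=0$ and $\Delta_1^j\le0$, with equality exactly on $L$. We use two observations.

- **(O1)** If $y$ is safe at $s\in C$, then $(\bar x_s,y)$ stays in $C$. This follows from (C1).
- **(O2)** Suppose a lottery over states can leave $L$ and has $\mathbb E\Delta_i^j\ge0$ for both $i$. Then it can leave $C$, and both inequalities survive conditioning on leaving $C$.

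**Step 1: unilateral exits.** Let $y$ be safe at $s\in C$. Call $a$ an *opening* against $y$ if $(a,y)$ can leave $L$ and $\mathbb E[\Delta_1^4|s,a,y]\ge0$. An action that is not an opening has $\mathbb EV_1\le c_1$.

If openings exist, choose the one with the largest $\mathbb EV_1$, and use the single trial $(s,(1-\theta)\bar x_s+\theta a,y)$. By (O1) and (O2), the routine leaves $C$ and satisfies (R1). Conditioning on player 1's action does not change the law of the exit state. Conditioning on player 2's action changes it by at most $\theta$. This gives (R3).

Player 1's threat in the trial is at most $\max(c_1,\mathbb E[V_1|s,a,y])$, which is at most $\mathbb E_QV_1+O(\theta)$. Player 2's threat is at most $c_2+O(\theta)$.

If $H>c_1$, apply this construction to the state and action attaining $H$ against $y^\circ$. Then (R2) holds for the links as well, and we are done. From now on $H\le c_1$, so the links satisfy (R2) whenever (R1) holds.

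Now let $x,y$ both be safe at $s\in L$, with no opening against $y$. Every action that can leave $L$ against $y$ then has $\mathbb E\Delta_1^4<0$. Since $x$ is safe, $(x,y)$ stays in $L$. Define openings of player 2 against $x$ symmetrically. If one exists, the best one $b$ gives the trial $(s,x,(1-\theta)y+\theta b)$, and the same argument proves (R1)–(R3).

If neither player has an opening, call $(s,x,y)$ a *base*. A base stays in $L$ and has threats at most $c_i$.

**Step 2: joint exits.** A triple $(s,a,b)$ is a *joint exit* of a base $(s,x,y)$ if $(a,y)$ and $(x,b)$ stay in $L$, while $(a,b)$ can leave $L$. Its *vector* is $(\mathbb E[\Delta_i^4|s,a,b])_{i=1,2}$. We maintain an initially empty set $J$ of joint exits, each stored with a base.

Suppose that some convex combination of their vectors is nonnegative. Since we are in the plane, two vectors suffice, with weights $\pi_1,\pi_2$. Use the trials
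$$\big(s_j,\ (1-\theta)x_j+\theta a_j,\ (1-\theta\pi_j)y_j+\theta\pi_jb_j\big),\qquad j=1,2.$$
Only the pairs $(a_j,b_j)$ can leave $L$. They occur in the proportions $\pi_j$, up to a factor $1\pm\theta^2$. The fifth tilt absorbs this error, so (O2) gives (R1). Each trial is within $\theta$ of a base, which gives (R2). It leaves $L$ with probability at most $\theta$, even given one player's action, which gives (R3).

If there is no such combination, exact computation in the plane yields sparse $\alpha_1,\alpha_2\in(0,1]$ and a float $\omega>0$ such that
$$\alpha_1\mathbb E[\Delta_1^4|s,a,b]+\alpha_2\mathbb E[\Delta_2^4|s,a,b]\le-\omega\quad\text{for all }(s,a,b)\in J.\tag{5}$$

**Step 3: payoffs in one direction.** Let $\beta_1+\beta_2=1$ with $\beta_i\ge\theta$. We show how to find an opening, a new joint exit, or a recurrent class of a chain of bases on $L$ whose average reward $\bar r$ satisfies
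$$\textstyle\sum_i\beta_i(\bar r_i-c_i)\ge-O(\theta).\tag{6}$$

Choose $\tau_0$ below $\theta$, $\omega$, all positive transition probabilities, and all positive products $p(t|s,a,b)|V_i(t)-c_i|$. Let $\xi$ be as in the truncation of B.1. Choose floats $\lambda_i\le\min(\lambda_0(\xi),\xi)$ such that $\alpha_i\lambda_i$ is proportional to $\beta_i$, up to relative error $\theta$.

By (V2) and Lemma 5(a), applied to $\Gamma_i(L,\lambda_i)$, we compute stationary $x$ and $y$. Let $X_i(s)\in[-2\xi,0]$ be the expectation of $\langle f\rangle_3$ that player $i$ guarantees from $s$ with this strategy. Put $\lambda_i'=\lambda_i/(1-\lambda_i)$ and
$$\Phi_i(s,a,b)=\lambda_i'\big(\langle r_i(s,a,b)-c_i\rangle_3-X_i(s)\big)+\mathbb E\big[X_i(t)\mathbf 1_{t\in L}-X_i(s)+\Delta_i^3\,\big|\,s,a,b\big].$$
The Bellman inequalities say that $\Phi_1(s,x,b)\ge0$ for all $b$, and $\Phi_2(s,a,y)\ge0$ for all $a$. Also $\Phi_i=\mathbb E\Delta_i^3\pm O(\xi)$.

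Truncate $x$ and $y$ at a common $\tau$. By (3), $x^0$ and $y^0$ are safe. If there is an opening, Step 1 finishes the proof. Otherwise $(s,x_s^0,y_s^0)$ is a base for every $s\in L$.

Call $a$ *bad* at $s$ if it can leave $L$ against $y^0$, and define bad actions of player 2 symmetrically. A bad $a$ has $\mathbb E[\Delta_1^4|s,a,y^0]<0$, so $\mathbb E|V_1(t)-c_1|\ge\tau^2$. Therefore $\mathbb E[\Delta_1^3|s,a,y^0]\le-\tau^3/2$.

Let $x',y'$ be $x,y$ conditioned on the actions that are not bad. They are within $O(\tau^K)$ of $x^0,y^0$. Hence $\Phi_1(s,a,y')<0$ for bad $a$. Since $\Phi_1(s,x,y')\ge0$, we get $\Phi_1(s,x',y')\ge0$. Similarly, $\Phi_2(s,x',y')\ge0$.

Every pair of actions used by $(x',y')$ that can leave $L$ is a joint exit. If one of them is not in $J$, add it and return to Step 2. This happens at most $nm^2$ times.

Otherwise, let $q(s)$ be the probability of leaving $L$ from $s$ under $(x',y')$. Let $P'$ be the chain on $L$ in which these exits are replaced by self-loops. Let $\mu$ be a stationary distribution of $P'$, and put $\bar q=\sum_s\mu(s)q(s)$. Then
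$$\textstyle\sum_s\mu(s)\,\mathbb E[X_i(t)\mathbf 1_{t\in L}-X_i(s)]=-\sum_s\mu(s)q(s)X_i(s)\le2\xi\bar q.$$
Average $\alpha_1\Phi_1+\alpha_2\Phi_2\ge0$ under $\mu$ and use (5):
$$\textstyle0\le\sum_i\alpha_i\lambda_i'\big(\mathbb E_\mu\langle r_i-c_i\rangle_3+2\xi\big)+(4\xi-\omega)\bar q.$$
Since $\omega\ge4\xi$, the function $k(s)=\sum_i\beta_i(r_i(s,x^0,y^0)-c_i)$ has $\mu$-average at least $-O(\theta)$.

Let $P^0$ be the chain of $(x^0,y^0)$. Its positive entries are at least $\tau^3$, and it is within $O(\tau^K)$ of $P'$. Let $k^*$ be the largest stationary average of $k$ over its recurrent classes. Fix a root in each class, and let $Y(s)$ be the expected sum of $k-k^*$ before a root is reached. Then $\|Y\|_\infty=O(\tau^{-3n})$ and $k+P^0Y-Y\le k^*$. Averaging under $\mu$ gives
$$k^*\ge-O(\theta)-O(\tau^{K-3n})=-O(\theta).$$
By Fact 3, we can find a class satisfying (6).

**Step 4: staying.** Suppose that no exit routine is ever found. Run Step 3 with $\beta_1=\theta$. The class found has $\bar r_2-c_2\ge-O(\theta)$. If its *imbalance* $(\bar r_1-c_1)-(\bar r_2-c_2)$ is nonnegative, this class alone suffices. The case $\beta_1=1-\theta$ is symmetric.

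Otherwise, bisection gives two directions within $\theta$ of each other whose classes have imbalances of opposite signs. Let $g$ be the convex combination of their average rewards, with weights $\pi$ and $1-\pi$, that has imbalance zero. By (6), $g_i\ge c_i-O(\theta)$ for both $i$. All these averages need only be computed within $\theta$.

In round $k$ of the stay routine, go to the first class and play its bases for $\lfloor\pi k\rfloor$ stages. Then go to the second class and play its bases for $k-\lfloor\pi k\rfloor$ stages. Travel times have uniformly geometric tails. By the strong law for finite Markov chains, the average reward converges almost surely to the corresponding combination. Only bases and links are used, so the threats are at most $c_i+\varrho$. ∎

### B.4 Proof of Lemma 9

**(a)** Against $y$, let player 1 use (V1) at free states. At chance states (R1) applies. Lemma 3(a), for the potential $V_1$, shows that player 1 obtains at least $V_1-O(\theta)$. The same lemma, for $W_1$ and (F1), bounds this payoff by $W_1+O(\gamma)$.

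Against $x$, let player 2 use $y^*$. By (1) and (2), a bounded function $\Psi(U)=U\pm O(\theta)$ increases in expectation by at least $\zeta/2$ per stage. So the expected duration is $O(1/\zeta)$, and the payoff is at least $V_2-O(\theta)$. By (F2) and Lemma 3(a), this payoff is at most $W_2+O(\gamma)+O(\phi/\zeta)=W_2+O(\gamma)$.

The bounds on threats now follow from (F1) and (F2).

**Flows.** Put $h=2^{M\delta}$. Since $\delta\ge12\kappa$, the number $h$ dominates $1/\gamma$, $1/p_0$ and all polynomial factors. The *flow* of $(s,a,b,t)$ is $N(s,a)y_s(b)p(t|s,a,b)$. With one unit injected at each non-terminal state, flow is conserved. Lemma 3(b) gives
$$\textstyle\sum_sN(s)e_i(s,x,y)=O(1).\tag{7}$$
By (F1), (F2) and (7),
$$\textstyle\sum_{s,a}N(s,a)|d_1(s,a,y)|=O(\gamma),\qquad\sum_sN(s)|d_2(s,x,y)|=O(\gamma).\tag{8}$$

A costly action has spread at least $\delta$. By (7), the total costly flow is therefore at most $h$. Together with (F3) and the gaps between levels, this yields the following.

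- **(L1)** If $b$ is costly at $s$, the level of $\chi(s,b)$ is at least that of $\nu(s)$. If it is higher, then $N(s)y_s(b)\le h^{-11}$.
- **(L2)** Costly actions have probability at most $h^{-12}$. If $\nu(s,a)$ has a lower level than $\nu(s)$, then $x_s(a)\le h^{-11}$. At every $s$, some $\nu(s,a)$ has the same level as $\nu(s)$.

**(b)** The last claim follows from (L2). Fix a positive level $u$, and put $G=2^{Mu}\ge h^{12}$. By (F3), every edge of level $u$ carries flow at least $Gh^{-2}$.

Call *stray* the injected units and all flow that has $\nu(s,a)<u$ or a costly $b$. The stray flow totals at most
$$n+2nmGh^{-12}+h\le Gh^{-10}.$$

The target $t$ of an edge is not terminal, since the total terminal flow is at most $n$. It has $N(t)\ge Gh^{-2}$, so $\nu(t)\ge u$ by the gaps between levels. The set of states reachable from $t$ along edges loses only stray flow. By conservation, no edge can enter this set from outside. Hence every edge lies within a core.

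By (7), $W_i$ varies by at most $h^3/G$ on a core $F$. This proves (b).

We also record a cancellation. Consider the sum of flow times $W_i(t)-W_i(s)$ over the non-stray flow in $F$. It equals the sum over $s\in F$ of the net non-stray inflow at $s$ times $W_i(s)-W_i(s_F)$, for a fixed $s_F\in F$. These net inflows have total absolute value at most $2Gh^{-10}$. Therefore
$$\Big|\sum_{\text{non-stray flow in }F}\text{flow}\cdot\big(W_i(t)-W_i(s)\big)\Big|\le2h^{-7}.\tag{9}$$

**(c)** The claim for departures follows from (F1) and (L2). The claim about $W_2$ follows from the definition of cost.

For a core $F$ of level $u$, sum $N(s,a)d_1(s,a,y)$ over $s\in F$ and $\nu(s,a)\ge u$. The sum is $O(\gamma)$ by (8), and its cheap part is $O(\gamma)$ by (9). Restoring the other actions $a$, which is negligible by (L2), we obtain
$$\sum_{s\in F}\ \sum_{b\text{ costly}}N(s)y_s(b)\,d_1(s,x,b)=O(\gamma).$$
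Subtract the same identity for the cores of the next level that are contained in $F$. Only the states of level exactly $u$ remain. By (L1), we may discard the costs of higher level. So the sum over the events of the call is $O(\gamma)$. Dividing by its mass, which is at least $\theta$, proves (c).

**(d)** Let $b$ be costly at $s\in F$. By (L1), $\chi(s,b)\ge u$. By (a) and (b),
$$\mathbb E[V_2(t)|s,x,b]\le W_2(R)-u+O(\theta).\tag{10}$$
Let $s$ maximize $U$ on $F$. By (2), some $b$ has $\mathbb E[\langle U(t)-U(s)\rangle_8|s,x^u,b]>0$. This action can leave $F$, so it is costly. Then (10) gives $U(s)\le W_2(R)-u+O(\theta)$, which bounds $V_2$ on all of $F$. Cheap actions stay in $F$ against $x^u$, so (10) holds for them too.

**(e)** Contract each region to a node, and delete the flow that is non-stray at level $u_0$. The remaining flow is conserved. After normalization it defines an absorbing *ideal chain*. That flow is the expected number of uses of each transition when one copy of the chain starts from each original non-terminal state.

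Give a region $R$ the potential $W_i(R)$. This alters the flow-weighted drifts by at most $O(Gh^{-10}\cdot h^3/G)$, where $G=2^{Mu_0}$. By (8) and (9), the sum over nodes of outflow times absolute drift is $O(\gamma)$. So the ideal chain has payoff $W_i\pm O(\gamma)$ from every node.

Next delete all costly flow, except that of events in retained calls with $a$ in the support of the corresponding $x^u$. By (L1) and (L2), and because there are at most $n$ calls, the deleted mass is $O(\theta)$. Couple the renormalized chain with the ideal chain until a deleted transition is used. From every node, the two agree until termination with probability $1-O(\theta)$. So the renormalized chain terminates almost surely, with payoff $W_i\pm O(\theta)$.

By (L2), its transition probabilities agree with those of the chain in (e) up to factors $1\pm O(\theta)$. Fact 3 completes the proof. ∎

### B.5 Proof of Lemma 10

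By Lemma 9(e), $Z_i=W_i(s)\pm O(\theta)$ whenever $s$ is treated as a new initial state. While the players go to a state within a core, $Z_i$ is constant. The *value* of an item or event is the expectation of $Z_i$ at its outcome. It obeys Lemma 9(c) up to $O(\theta)$.

**(P1).** At free states outside regions, use Lemma 9(a). In an exit routine outside a visit, use (R2), (R3) and Lemma 9(a). In a stay routine, use Lemma 7(b).

During a visit, every move played at a free state is within $O(\theta)$ of $(x_s,y_s)$. An exit routine used while going to a state within a core $F$ has $Q$ supported in $F$. So its threats are at most $\max_FV_i+O(\theta)$.

For player 1, all items have value $W_1(R)\pm O(\theta)$. Hence $Z_1$ has this value throughout the visit, and Lemma 9(a) suffices.

For player 2, put $b_R=W_2(R)-u$ if there is a full call of level $u$, and $b_R=W_2(R)$ otherwise. By Lemma 9(a) and (d), all of player 2's threats during the visit are at most $b_R+O(\theta)$.

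Let $A_j$ be the value of $Z_2$ when item $j$ starts. It is the average value of items $j,j+1,\dots$, and $A_1=W_2(R)\pm O(\theta)$. We claim that $A_j\ge b_R-O(\theta)$.

Discarding the lowest items does not decrease the average of the non-full items, up to $O(\theta)$. This proves the claim when there is no full call. If there is one, its value is $b_R\pm O(\theta)$, and its conditional weight increases with $j$. So $A_j$ is at least the minimum of $A_1$ and that value, up to $O(\theta)$. This proves the claim.

During a departure, $Z_2$ lies between $A_j$ and $A_{j+1}$, or equals $A_j$ for the last item. On the way to the core $F$ of a call, $Z_2=A_j$. Once in $F$, it lies between $A_j$ and the call's value, up to $O(\theta)$. There Lemma 9(d) bounds the threats by the call's value as well. This proves (P1).

**(P2).** Let the *anchors* of player $i$ be the numbers $W_i(s)$. For player 2, add the numbers $W_2(R)-u$ for all calls. There are at most $2n$ anchors. Call a stage *anchored* if $Z_i$, and $Z_i+\mathrm{adv}_i$ for every action in the support, lie within $\varrho=O(\theta)$ of a single anchor.

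The following stages are anchored.

- Stages at free states outside regions are anchored for both players, by (F1), (F2) and the cheapness of the actions of $\tilde y$.
- Stages of an exit routine outside a visit are anchored for both players, by (R3).
- Stages that enforce a call are anchored for both players. Each event has player 2's value near the same anchor. Player 1's action matters only with probability at most $\theta$, and the position in the cycle changes the selection probabilities by factors $1\pm O(\theta)$.
- All tries are anchored for player 1, by Lemma 9(c).

Advantages vanish in stay routines and while going to a state within a core. Player 2's advantage also vanishes in the tries of a call, since $Z_2$ then depends only on whether player 1 plays $a$. The only remaining stages are the tries of departures, for player 2.

Let $\psi$ be a convex function with $\psi(0)=\psi'(0)=0$, whose second derivative is $2$ within $\varrho$ of an anchor and $0$ elsewhere. Its oscillation on $[0,1]$ is $O(\theta)$. The process $\psi(Z_i)$ is a submartingale. At an anchored stage, Jensen's inequality shows that its conditional expected increase is at least the conditional expectation of $\mathrm{adv}_i^2$. So anchored stages contribute $O(\theta)$ in total.

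Finally, consider a try of a departure $(s,a)$ at rate $\beta\le\theta$. Let $Y$ be the expected next value of $Z_2$, given that player 1 plays $a$ and given player 2's action. If player 1 does not play $a$, the next value does not depend on player 2's action. Thus $\mathrm{adv}_2=\beta(Y-\mathbb EY)$, and
$$\mathbb E\,\mathrm{adv}_2^2=\beta^2\operatorname{Var}Y\le\theta\operatorname{Var}(\text{next value of }Z_2).$$
These conditional variances have expected sum at most $1$, because $Z_2$ is a martingale in $[0,1]$. So these stages contribute at most $\theta$. In every case $|\mathrm{adv}_i|=O(\theta)$. ∎
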